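\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
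\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Group Ring Valued Modular Symbols and Selmer Groups of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-CM modular elliptic curve over a totally real field $F$. We prove the analogue for $E$ of the Fitting ideal form of the Brumer--Stark conjecture. Let $H/F$ be abelian with group $G$, and let $p$ be an ordinary prime, subject to explicit conditions which allow $p$ to divide $|G|$. Then the Mazur--Tate element lies in the Fitting ideal over $\Z_p[G]$ of the dual Selmer group of $E/H$, and generates it after inverting $p$. For all such $p$ outside a set of density zero, it generates the Fitting ideal integrally. We use group ring valued Hilbert modular forms and trivial zeros at auxiliary primes to deduce this from the non-equivariant main conjecture over CM fields.
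\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Brumer--Stark conjecture for elliptic curves}
Dasgupta and Kakde \cite{DK} proved the Brumer--Stark conjecture at odd primes by computing a Fitting ideal. For an abelian CM extension of a totally real field, they showed that the Stickelberger element generates the Fitting ideal of the minus part of a Selmer module over the group ring. Their proof applies Ribet's method to group ring valued Hilbert modular forms, some of which are supplied by Silliman \cite{Si}.

Mazur and Tate \cite{MT} attached Stickelberger elements to elliptic curves and conjectured that they too lie in Fitting ideals of Selmer groups. Over $\Q$ much of this is known, by work of Kurihara \cite{Ku}, Kataoka \cite{Kat}, Bullach--Honnor \cite{BH} and others. These results rest on Kato's Euler system \cite{Ka}, which has no known geometric counterpart over a general totally real field. There, Bergunde--Gehrmann \cite{BG} proved the vanishing predicted by the primes of split multiplicative reduction. Heegner points control the self-dual twists of $E$ (see \cite{Lo}, \cite{Ne2}), but the twist of $E$ by a character of $F$ of order greater than $2$ is not self-dual.

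In this paper we compute the Fitting ideal over an arbitrary totally real field.

\subsection{Statement of results}
Let $F$ be a totally real field, and let $E/F$ be a modular elliptic curve of conductor $\fn$ without complex multiplication. Fix a finite abelian extension $H_0/F$ of exponent $n$; the case $H_0=F$ is already of interest. We call a prime $p$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] $p\geq 7$, $p\equiv 1 \pmod n$, and $p$ splits completely in $H_0$;
\item[(A2)] $E$ has good reduction at each $v\mid p$, with $a_v(E)\not\equiv 0,\pm1 \pmod p$;
\item[(A3)] $G_F\to\Aut(T_pE)$ is surjective;
\item[(A4)] for each $v\mid\fn$ we have $p\nmid (\N v)^{2n}-1$, and $p\nmid\ord_v(j_E)$ if $\ord_v(j_E)<0$.
\end{itemize}
By theorems of Serre \cite{Se}, conditions (A2)--(A4) exclude a set of density zero. So the admissible primes have positive density.

Let $H_1/F$ be any finite abelian $p$-extension unramified at $p\fn$. Put $H=H_0H_1$ and $G=\Gal(H/F)$. Let $S$ be a finite set of primes of $F$, none above $p$, containing the primes which divide $\fn$, ramify over $\Q$, or ramify in $H$. Define
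\[ \Sel^S(E/H)=\ker\Big(H^1(H,E[p^\infty])\to\prod_{w\nmid S}H^1(H_w,E)\Big). \]
We give its Pontryagin dual the contragredient action of $G$. Hilbert modular symbols give an element $\theta^S_H\in\Z_p[G]$ such that, for all characters $\xi$ of $G$,
\begin{equation}\label{e:theta}
\xi(\theta^S_H)=g_S(\xi)\,\frac{L^S(E,\xi,1)}{\Omega^{\sgn(\xi)}}.
\end{equation}
Here $g_S(\xi)$ is a Gauss sum, and the $\Omega^{\epsilon}$ are the periods of the newform of $E$ (see \S\ref{ss:symbols}). In \S\ref{ss:proofs}, we prove:

\begin{ithm}\label{t:main}
Let $p$ be admissible. Then $\Fitt_{\Z_p[G]}(\Sel^S(E/H)^\vee)$ is a principal ideal $(a^S_H)$, and
\[ \theta^S_H=u\cdot a^S_H \quad\text{for some } u\in\Z_p[G]\cap\Q_p[G]^*. \]
\end{ithm}

\begin{ithm}\label{t:exact}
For all admissible $p$ outside a set of density zero, which depends only on $E$ and $H_0$, and for all $H_1$ and $S$,
\[ \Fitt_{\Z_p[G]}\big(\Sel^S(E/H)^\vee\big)=(\theta^S_H). \]
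\end{ithm}

There is no hypothesis on the analytic rank. When $L(E/H,1)\neq0$, Theorem \ref{t:exact} is the statement predicted by the equivariant Tamagawa number conjecture, with automorphic periods in place of N\'eron periods. We do not compare these two kinds of periods, and we prove nothing at supersingular primes. The following is a formal consequence of Theorem \ref{t:main}.

\begin{icor}\label{c:mt}
Let $p$ be admissible. Then $\theta^S_H$ lies in the Fitting ideal of $\Sel_{p^\infty}(E/H)^\vee$. In particular it annihilates this module, and it lies in the $r$-th power of the augmentation ideal for $r=\operatorname{rank}E(F)$. For each character $\xi$ of $G$, the $\xi$-part of $\Sel_{p^\infty}(E/H)$ is finite if and only if $L(E,\xi,1)\neq0$.
\end{icor}

\subsection{Method}
The main input is the main conjecture for $E$ over CM fields, due to Wan \cite{Wa}, Hung \cite{Hu}, Longo \cite{Lo} and Wang \cite{Wg}. Applied to an abelian extension, it controls only a product over all characters. Burungale--Castella--Skinner \cite{BCS} separate such a product over $\Q$ by using an Euler system for each factor. We separate it by means of Euler factors.

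An $L$-value twisted by characters ramified at $q$ has a trivial zero where the Euler factor at $q$ vanishes. Given a point of a family of tame characters, we choose auxiliary primes so that \emph{every} branch of the algebraic $L$-function through that point contains a locus of trivial zeros (Lemma \ref{l:minimal}). The position of this locus then tells us which analytic factor the branch divides.

Several ingredients are borrowed. Killing Selmer groups with auxiliary primes goes back to Kolyvagin, and we follow Mazur--Rubin \cite{MR}. Limits over tame characters appear in Taylor--Wiles patching, in Sweeting's ultraprimes \cite{Sw}, and in the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN}. The idea that Euler factor relations force exact statements over group rings appears, for $\mathbf{G}_m$, in Bullach--Burns--Daoud--Seo \cite{BBDS}.

\medskip
\noindent\textbf{Notation.}
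We fix embeddings of $\overline\Q$ in $\C$ and $\overline\Q_p$. The ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$. We write $x\sim y$ if $x$ and $y$ differ by a unit. Put $T=T_pE$ and $P=\Gal(H_1/F)$. The Euler factor $L_v(E,\xi,1)^{-1}$ is denoted $P_v(\xi)$, also when $\xi$ takes values in a group ring. We write $\fd$ for a different, $e$ for the standard additive character, $t(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$.

\section{Modular symbols and Selmer complexes}

\subsection{Division in group rings}
\begin{lemma}\label{l:divide}
Let $R$ be a power series ring over $\cO$, let $G'$ be a finite abelian $p$-group, and let $x,y\in R[G']$. Suppose that the augmentation of $y$ is non-zero modulo $\varpi$, and that $\psi(y)$ divides $\psi(x)$ after inverting $p$ for every character $\psi$ of $G'$. Then $y$ divides $x$ in $R[G']$.
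\end{lemma}
\begin{proof}
We have $x/y\in R[G'][1/p]$, and $y$ is a non-zero-divisor in $(R/\varpi)[G']$.
\end{proof}

\subsection{Modular symbols}\label{ss:symbols}
We recall the construction of \cite{Ma}; see also \cite{BG}. Let $f$ be the newform of $E$. For a signature $\epsilon$, the $\epsilon$-part of $f$ defines a class in the middle degree compactly supported cohomology of the Hilbert modular variety. Write this class as $\Omega^\epsilon$ times a primitive integral class.

Let $g\in\GL_2(\A_F^f)$, and let $U\subset\widehat\cO_F^*$ be an open subgroup with $g^{-1}t(U)g$ in the level group. The map $y\mapsto t(y)g$ from $F^*\backslash\A_F^*/U$ to the Hilbert modular variety is proper. So the integrals of the class over its components lie in $\Omega^\epsilon\Z$.

Let $\chi$ be a character of $\Gal(H_0/F)$, and let $c_v$ be the larger of $1$ and the conductor exponent of $\chi_v$. The $S$-depletion of $f$ is a $\Z_{(p)}$-linear combination of translates of $f$. Translate it by $n((\varpi_v^{-c_v})_{v\in S})$, and sum its integrals against $\chi$ and the class in $P$. This defines the $\chi$-component of $\theta^S_H$. The Mellin transform gives \eqref{e:theta}, with
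\[ g_S(\xi)=\prod_{v\in S}\sum_y\xi_v(y)\,e_v(y\varpi_v^{-c_v}), \]
where $y$ runs over the generators of $\fd_v^{-1}$ modulo $1+\varpi_v^{c_v}\cO_v$. Since $g_S(\chi)$ is a $p$-adic unit, the $g_S(\xi)$ are the values of a unit of $\overline\Z_p[G]$. Hence, for $q\notin S$,
\begin{equation}\label{e:an-euler}
\theta^{S\cup\{q\}}_H\sim P_q\cdot\theta^S_H.
\end{equation}

We also use the same construction for the newform $f\otimes\xi$, with $\xi$ fixed. It shows that the element interpolating the values $L^{S\cup Q}(E,\xi\psi,1)$ can be divided by $\prod_{v\in S}P_v$ with bounded denominators. Here $\psi$ runs over the characters of an abelian $p$-extension ramified only in a set $Q$ disjoint from $S$. The bound is independent of the extension and of $Q$.

\subsection{Selmer complexes}\label{ss:selmer}
Let $k$ be $F$ or the CM field $K$ defined in \S\ref{ss:fields}. Let $A$ be a complete local noetherian $\Z_p$-algebra with finite residue field. Let $\xi\colon G_k\to A^*$ be a character which is unramified outside $Sp\infty$ and residually trivial at the primes above $p$. For $v\mid p$, let $T_v^-$ be the unramified quotient of $T$. Following \cite{Ne1}, put
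\[ C^S(\xi)=\operatorname{Cone}\Big(R\Gamma(G_{k,Sp},T\otimes\xi)\to\bigoplus_{v\mid p}R\Gamma(k_v,T_v^-\otimes\xi)\Big)[-1]. \]
This perfect complex commutes with base change and has Euler characteristic zero. By (A3) and duality, its reduction has cohomology only in degrees $1$ and $2$. So it is represented by a square matrix in these degrees. Let $a^S(\xi)\in A$ be the determinant, which is defined up to a unit.

Let $\xi$ be the universal character of $G$. By (A2) and Shapiro's lemma, $H^1(C^S(\xi)\otimes A^\vee)=\Sel^S(E/H)$, taking one local factor $A$ of $\Z_p[G]$ at a time. So $a^S_H:=a^S(\xi)$ generates the Fitting ideal in Theorem \ref{t:main}.

For $q\notin S$ the localization triangle gives
\begin{equation}\label{e:alg-euler}
a^{S\cup\{q\}}(\xi)\sim P_q(\xi)\,a^S(\xi).
\end{equation}
Suppose that $\xi$ is a fixed finite order character $\xi_0$ times a character unramified at $v\in S$. Then, after inverting $p$, the quotient $a^S(\xi)/P_v(\xi)$ is the determinant of the complex with the unramified condition at $v$. If $\xi_0$ has order prime to $p$, this holds integrally and is compatible with reduction modulo $p$, because $H^1(I_v,T\otimes\xi_0)$ is torsion-free by (A4).

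\section{Group ring valued Rankin--Selberg convolutions}

\subsection{Auxiliary fields}\label{ss:fields}
Fix a character $\chi\colon\Gal(H_0/F)\to\Z_p^*$. Choose a character $\varepsilon$ of $F$ with $\varepsilon^2=1$, of the same signature as $\chi$, and trivial at $S$ and at $p$. Until \S\ref{ss:proofs}, we replace $(E,\chi)$ by $(E^\varepsilon,\chi\varepsilon)$ and add the conductor of $\varepsilon$ to $S$. The field $H_\chi$ cut out by $\chi$ is then totally real. At the new bad primes $E$ has potentially good reduction and $E[p]$ is absolutely reducible, so (A4) will not be needed there.

Choose primes $\ell_0\equiv3$ and $\ell_1\equiv1\pmod4$ with two properties. First, $p$ and all rational primes below $S$ split completely in $\Q(\sqrt{-\ell_0},\sqrt{\ell_1})$. Second, $\ell_1$ splits in $\Q(\sqrt{-\ell_0})$. Put
\[ L=H_\chi(\sqrt{\ell_1}),\qquad K=L(\sqrt{-\ell_0}),\qquad \Sigma=S\cup\{v\mid\ell_0\ell_1\}. \]
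Then $L$ is totally real of even degree $d$, and $K/L$ is a CM extension ramified above $\ell_0$. Let $\Xi$ be the character group of $\Gal(K/F)$. Its elements take values in $\Z_p^*$.

A prime of $F$ or $L$ is \emph{allowed} if it does not divide $p\fn$ and its residue characteristic splits in $\Q(\sqrt{-\ell_0})$ or in $\Q(\sqrt{-\ell_0\ell_1})$. Allowed primes of $L$ split in $K$. The primes ramified in $H_1$ are allowed.

Let $\Gamma\cong\Z_p^d$ be the anticyclotomic Galois group of $K$, and let $\widetilde\Gamma\cong\Z_p^{d+1}$ be its product with the cyclotomic one. The Euler factor at any prime not above $p$ is non-zero modulo $p$ on $\widetilde\Gamma$. At an allowed prime it is non-zero modulo $p$ on $\Gamma$, because Frobenius is non-trivial in $\Gamma$.

\subsection{The measure}
In this subsection $f$ is the newform of $E/L$. Let $B(h_1,h_2)=\int h_1h_2$ over $\PGL_2(L)\backslash\PGL_2(\A_L)$. We give the level group of $f$ volume $1$ and use the hyperbolic measure at infinity. Let $f^D$ be the primitive $\Z$-valued transfer of $f$ to the definite quaternion algebra over $L$ of discriminant $1$. Put
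\[ \Omega_K=\pi^{2d}B(\bar f,f)/\langle f^D,f^D\rangle. \]
This is the Gross period, up to a power of $2$.

For $w\mid p$ let $\alpha=\alpha_w$ be the unit root. For a finite order character $\xi$ of $K$, put $e_p(\xi)=\prod_{w\mid p}e_w(\xi)$, where
\[ e_w(\xi)=\begin{cases}(1-\xi_w(p)\alpha^{-1})(1-\xi_w(p)^{-1}\alpha^{-1})&\text{if $\xi_w$ is unramified,}\\ \alpha^{-c}\sum_{x\in(\Z/p^c)^*}\xi_w(xp^{-c})e(xp^{-c})&\text{if $\xi_w$ has conductor } p^c>1.\end{cases} \]

For a fixed tame character, the following is Hida's construction \cite{Hi}. We need its integrality over the group ring.

\begin{prop}\label{p:measure}
Let $\cS$ be a finite set of primes of $L$, prime to $p$ and containing those above $\Sigma$. Let $G'$ be the Galois group of an abelian $p$-extension of $L$ ramified only at allowed primes in $\cS$. There are $\bL^{\cS}\in\Z_p[[\widetilde\Gamma]][G']$ and $g\in\overline\Z_p[G']^*$ such that, for all finite order characters $\xi$ of $\widetilde\Gamma\times G'$,
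\[ \xi(\bL^{\cS})=\xi(g)\,e_p(\xi)\,L^{\cS}(E/K,\xi,1)/\Omega_K. \]
\end{prop}

\begin{proof}
It suffices to treat one finite quotient of $\widetilde\Gamma\times G'$ at a time. Take $N$ large in terms of this quotient. Let $\pi(\xi)$ be the weight one theta representation, with central character $\omega$. For $v\mid p$ put $w_N=t(p^{-N})\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\smallskip\noindent\textbf{The forms.}
Let $\vartheta'\in\pi(\xi)$ be the following holomorphic vector. It is normalized spherical outside $\cS p$. At $v\in\cS$ its Kirillov function is the characteristic function of the generators of $\fd_v^{-1}$. At $v\mid p$ its Kirillov function is $\omega1_{\Z_p^*}$. Put $\vartheta=(\prod_{v\mid p}w_N^{-1})\vartheta'$.

Let $\cE$ be the holomorphic weight one Eisenstein series of \cite{Ja} at $s=1/2$, with central character $\omega^{-1}$. We take the Schwartz function to be standard outside $\cS p$, and
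\[ \Phi_v(x,y)=1_{\varpi_v^N\cO_v}(x)\,\omega^{-1}(y)1_{\cO_v^*}(y)\qquad(v\in\cS\text{ or }v\mid p). \]
Put $\cE'=\prod_{v\mid p}(p^{N/2}\omega_v(p)^{-N}w_N)\cE$, and
\[ h_\xi=\Tr\big(U^{N-1}(\vartheta'\cE')\big). \]
Here $U=\prod_{v\mid p}U_v$, and $\Tr$ is the trace at $\cS$ from level $K_0(\varpi_v^N)$ to the level of $f$. So $h_\xi$ has weight $2$, trivial character, and level $K_0(p)$ at $p$.

\smallskip\noindent\textbf{Integrality.}
At $v\mid p$, direct integration shows that the Whittaker function of $\cE'$ takes the value $|y|^{1/2}\omega^{-1}(y)1_{\Z_p}(y)$ at $t(y)$. At $v\nmid p$ its value is
\[ |y|^{1/2}\int\widehat\Phi_v(xy,x^{-1})\,\omega(x)\,d^*x,\qquad \operatorname{vol}(\cO_v^*)=1. \]
The integrand is $\cO_v^*$-invariant, so this integral is a $p$-integral combination of values of $\omega$.

The Fourier coefficients of $\vartheta'$ are supported on indices prime to $p$. So only coefficients of $\cE'$ of index prime to $p$ occur in $U^{N-1}(\vartheta'\cE')$; in particular its constant term does not. Hence the forms $U^{N-1}(\vartheta'\cE')$ are the specializations of one group ring valued form with $p$-integral $q$-expansion. By the $q$-expansion principle at the $p$-unramified cusps (see \cite[\S\S6--7]{Si}), translation away from $p$ preserves integrality. So the same holds for the $h_\xi$.

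Let $f_\alpha$ be the ordinary stabilization of $f$, and $\bar f_\alpha$ the corresponding antiholomorphic vector. The functional
\[ \ell(h)=(p+1)^d\,B\big((\textstyle\prod_{v\mid p}w_1)\bar f_\alpha,h\big) \]
factors through the projection to $f_\alpha$, and
\[ \ell(f_\alpha)=B(\bar f,f)\prod_{v\mid p}\alpha(1-\alpha^{-2})(1-p\alpha^{-2}). \]
The product is a unit by (A2). By (A2) again, $f_\alpha$ is not congruent to a form that is new at a prime above $p$. So its congruence number equals that of $f$. This is $\langle f^D,f^D\rangle$ up to a unit, by Fujiwara's freeness theorem \cite{Fu} at minimal level; see \cite[Theorem 86]{Wa}. Therefore $\pi^{2d}\ell/\Omega_K$ is $p$-integral on $p$-integral forms.

\smallskip\noindent\textbf{Interpolation.}
At each $v\mid p$ we have
\[ B(w_1\bar f_\alpha,U_v^{N-1}h)=p^{N-1}B(w_N\bar f_\alpha,h). \]
So $\ell(h_\xi)$ is the Rankin--Selberg integral $B(\bar f_\alpha,\vartheta\cE)$, multiplied by $\prod_{v\mid p}p^{N/2}\omega_v(p)^{-N}$ and by the indices of the groups $K_0(\varpi_v^N)$. On unfolding, these indices cancel the volumes of the same groups. The local integral at $v\in\cS$ is then a $p$-adic unit independent of $\xi$. At $v\mid p$ it is
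\[ \int W_\vartheta(t(y))|y|^{z-1/2}\,d^*y,\qquad p^{-z}=\alpha/p. \]
By the local functional equation this equals $\gamma(z,\pi(\xi)_v)^{-1}\omega_v(p)^N\alpha^Np^{-N/2}$. Hence
\[ \prod_{v\mid p}\alpha^{-N}\cdot\pi^{2d}\ell(h_\xi)=C\prod_{v\mid p}\gamma(z,\pi(\xi)_v)^{-1}L^{\cS p}(E/K,\xi,1)=C\,e_p(\xi)L^{\cS}(E/K,\xi,1). \]
The constant $C$ is a $p$-adic unit, as it involves only $2$, $i$ and square roots of norms of divisors of $\fd$.

This gives an element with $\overline\Z_p$-coefficients. By Shimura's reciprocity law \cite[Theorem 4.2]{Sh}, multiplying by the tame Gauss sums of $\omega$ and by a constant unit brings the coefficients into $\Z_p$. These Gauss sums are the values of a unit of $\overline\Z_p[G']$, as in \S\ref{ss:symbols}.
\end{proof}

Let $\ba^{\cS}\in\Z_p[[\widetilde\Gamma]][G']$ be the determinant of \S\ref{ss:selmer} for $k=K$. For a character $\varphi$ of $G'$, let $\bL(\varphi)$ and $\ba(\varphi)$ be $\varphi(\bL^{\cS})$ and $\varphi(\ba^{\cS})$ divided by the Euler factors at $\cS$. The element $\bL(\varphi)$ is the primitive $p$-adic Rankin--Selberg $L$-function, which is a bounded measure (\cite{Hi}, \cite[Theorem A]{Di}).

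Let $Q\subset\cS$ contain the primes ramified in $G'$. By Lemma \ref{l:divide}, dividing by the Euler factors at $\cS\smallsetminus Q$ gives integral elements
\[ \bL^Q,\ \ba^Q\in\Z_p[[\widetilde\Gamma]][G']. \]

\subsection{The main conjecture over CM fields}
We use the following known results.

\begin{theorem}\label{t:input}\
\begin{enumerate}
\item \emph{(Wan \cite[Theorem 3]{Wa}; see also \cite[\S3]{BCS}.)} Let $L'$ be a totally real field of even degree in which $p\geq7$ is unramified. Let $E/L'$ be modular of conductor $\fn'$, with good ordinary reduction above $p$. Let $K'/L'$ be a CM quadratic extension, ramified at some finite prime, in which the primes dividing $p\fn'\operatorname{disc}(L')$ split. Assume that:
\begin{itemize}
\item the Galois image on $E[p]$ contains $\SL_2(\F_p)$;
\item $E$ is a minimal lift of $E[p]$;
\item there is no prime $v$ with $\N v\equiv-1\pmod p$ at which $E[p]$ is absolutely irreducible, but absolutely reducible on inertia.
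\end{itemize}
Then, over the $\Z_p^{[L':\Q]+1}$-extension of $K'$ and after inverting $p$, the $p$-adic $L$-function of $E$ divides the characteristic series of the dual Selmer group.
\item \emph{(Hung \cite[Theorem B]{Hu}.)} For $E$, $K/L$ and $p$ as in \S\ref{ss:fields}, let $\mathfrak p\mid p$ be a prime of $L$, so that $L_{\mathfrak p}=\Q_p$. The restriction of $\bL(1)$ to the $\mathfrak p$-anticyclotomic $\Z_p$-extension is non-zero modulo $p$.
\item \emph{(Wang \cite[Theorem 1]{Wg}, extending \cite{Lo}.)} On that $\Z_p$-extension, $\ba(1)$ divides $\bL(1)$.
\end{enumerate}
\end{theorem}

In (2) and (3), the restriction of $\bL(1)$ is the square of the theta element up to a unit. The hypotheses (CR$^+$), (PO) and ($\fn^+$-DT) of \cite{Wg} follow from (A1)--(A4). Ihara's lemma, which is assumed in \cite{Wg}, is proved in \cite{MS}.

\begin{corollary}\label{c:norm}
Let $\varphi$ be a character of $L$ of order dividing $p^N$, ramified only at allowed primes. After restriction to $\Gamma$:
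\begin{enumerate}
\item $\bL(\varphi)$ and $\ba(\varphi)$ generate the same non-zero ideal modulo $\varpi$;
\item $\prod_j\bL(\varphi^j)\sim\prod_j\ba(\varphi^j)$, where $j$ runs over $(\Z/p^N)^*$;
\item $\bL(\varphi^{-1})\sim\bL(\varphi)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Parts (1) and (2) of the theorem give $\ba(1)=h\bL(1)$ with $h\in\Z_p[[\widetilde\Gamma]]$. Part (3) shows that $h$ is a unit. If $\varphi$ is ramified exactly at $Q$, then $\bL(\varphi)=\varphi(\bL^Q)$ is congruent to $\bL(1)$ times the Euler factors at $Q$, up to a unit. The same holds for $\ba$. This gives (1).

Theorem \ref{t:input}(1) applies to the field $L'$ cut out by $\varphi$ and to $K'=KL'$. Indeed, $L'/L$ is a $p$-extension ramified only at allowed primes, and the last two hypotheses follow from (A4). By the Artin formalism, $\prod_{\varphi'\in\langle\varphi\rangle}\bL(\varphi')$ divides $\prod_{\varphi'\in\langle\varphi\rangle}\ba(\varphi')$ after inverting $p$. By (1) the quotient is a unit. Dividing by the same identity for $\varphi^p$ gives (2).

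Part (3) is the functional equation, since $L(E/K,\nu^{-1}\varphi^{-1},s)=L(E/K,\nu\varphi^{-1},s)$ for anticyclotomic $\nu$.
\end{proof}

From now on $\bL$ and $\ba$ are always restricted to $\Gamma$.

\section{Horizontal families}

\subsection{Definition}
Let $k=F$ or $L$. An allowed prime of $k$ outside $\Sigma$ is \emph{harmless of level $m$} if it splits completely in $K(\mu_{p^m})$ and its Frobenius acts on $E[p]$ by $-1$. For all twists we consider, the Euler factor at a harmless prime is a unit and the local cohomology vanishes.

\begin{lemma}\label{l:gw}
Let $U$ be a finite set of primes of $k$ containing those above $p$. Any collection of characters $G_{k_v}\to\Z/p^m$, $v\in U$, comes from a character of $G_k$ which is unramified outside $U$ and a set of harmless primes. These may be chosen outside any given finite set.
\end{lemma}
\begin{proof}
By Poitou--Tate duality it suffices to find, for each non-zero $x\in H^1(G_{k,U},\mu_{p^m})$, infinitely many harmless primes at which $x\neq0$. Let $M=K(E[p],\mu_{p^m})$. The group $\Gal(M/k)$ has a central element acting non-trivially on $\mu_p$, so $x|_{G_M}\neq0$. Now apply Chebotarev's theorem to the coset of $G_M$ which is trivial on $K(\mu_{p^m})$ and is $-1$ on $E[p]$.
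\end{proof}

A \emph{family} over $k$ is a sequence of homomorphisms $\Psi_m\colon G_k\to(\Z/p^m)^s$, $m\geq1$, unramified at $\Sigma$ and $p$. We require it to be built from the trivial family by the following two operations, which Lemma \ref{l:gw} makes possible.
\begin{itemize}
\item \emph{Adjoining a variable.} Append one character ramified only at new harmless primes. Its unramified restrictions at $\Sigma$ may be prescribed.
\item \emph{Adjoining primes $q_1,\dots,q_r$.} Here $q_i=(q_{i,m})_m$, where the $q_{i,m}$ are distinct new allowed primes with $\N q_{i,m}\equiv1\pmod{p^m}$. Append $r$ pairs of characters, ramified only at these primes and at new harmless primes. Under the new characters, the decomposition group at $q_{i,m}$ maps onto the $i$-th factor $(\Z/p^m)^2$, with inertia mapping onto its first coordinate.
\end{itemize}
We also require each coordinate character to be totally ramified at a harmless prime where the others are unramified. This makes the field cut out by $\Psi_m$ linearly disjoint from the other fields in play.

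Put $R=\cO[[\Z_p^s]]$ if $k=F$, and $R=\cO[[\Gamma\times\Z_p^s]]$ if $k=L$. The variables attached to $q_i$ are $X_i$, for inertia, and $Y_i$, for Frobenius.

Fix a non-principal ultrafilter on the indices $m$. Since $R$ is compact, a sequence of elements of the group rings of level $m$ has a limit in $R$. We apply this to our $L$-elements and determinants, with the Euler factors removed at the primes of the family only. We obtain:
\begin{itemize}
\item $\theta_\xi,\,a_\xi\in R[1/p]$, for $k=F$ and $\xi=\eta\psi$, where $\eta\in\Xi$ and $\psi$ is a character of $P$;
\item $\bL_\varphi,\,\ba_\varphi\in R$, for $k=L$ and $\varphi$ as in Corollary \ref{c:norm}, whose conductor we add to $\Sigma$.
\end{itemize}
We call $\xi$ or $\varphi$ the \emph{base character}. By \eqref{e:an-euler}, \eqref{e:alg-euler} and Proposition \ref{p:measure}, each of these elements has the following property when a family is extended.
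\begin{itemize}
\item[$(*)$] Its restriction to $X_i=0$ is divisible by the Euler factor at $q_i$. Its restriction to the locus where all new $X_i$ vanish is the product of these Euler factors with a second factor. That factor becomes the old element, up to a unit, when the remaining new variables are set to $0$.
\end{itemize}
The Euler factor at $q_i$ involves $Y_i$, so it is non-zero modulo $\varpi$. Hence non-vanishing, and non-vanishing modulo $\varpi$, persist when a family is extended.

Galois cohomology also passes to the limit, as in \cite{Sw}. For a finite quotient of $R$, we take the ultralimit over $m$ of the cohomology of the corresponding twist of $T$. We then take inverse limits. For a fixed finite quotient the groups have bounded order, since harmless primes contribute nothing and there are boundedly many other primes. So perfectness, base change, cup products and Poitou--Tate duality hold in the limit.

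\subsection{Killing Selmer groups}
Put $k'=F$ if $k=F$, and $k'=K$ if $k=L$. Let $z\colon R\to\kappa$ be either a continuous homomorphism to a finite extension of $\Q_p$, or the reduction map to $\F_p$. Let $\cV$ be a finite set of base characters. For each of them, let $V$ be the corresponding twist of $T\otimes\kappa$ at $z$. It is a representation of $\mathbf G=\prod_mG_{k'}$.

Let $M_m$ be the compositum of $K(E[p^\infty])$ and the fields cut out by $\cV$, by $\Psi_m$, and by $\Gamma$ if $k'=K$. Let $\sigma=(\sigma_m)\in\mathbf G$. We assume:
\begin{enumerate}
\item[(i)] $H^2(k'_q,V)=0$ at the primes previously adjoined;
\item[(ii)] each $\sigma_m$ fixes $\mu_{p^\infty}$ and one of $\sqrt{-\ell_0}$, $\sqrt{-\ell_0\ell_1}$, and each $V/(\sigma-1)V$ is a line;
\item[(iii)] if $\kappa$ has characteristic $0$, then $\sigma$ is semisimple on each $V$; if $\kappa=\F_p$, then $\cV$ consists of one character, of order prime to $p$;
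\item[(iv)] if $k'=K$, the conjugate of $\sigma$ by complex conjugation has no fixed vector in $V$.
\end{enumerate}

\begin{lemma}\label{l:minimal}
One can adjoin primes $q_1,\dots,q_r$, whose Frobenius elements in $k'$ agree with $\sigma$ on the fields $M_m$ in the limit, with the following property. For each character in $\cV$, the new determinant vanishes to order at most $r$ at $z'=(z,0)$. If $|\cV|=1$, it vanishes to order at most $r$ along every line through $z'$ on which no $X_i$ is identically zero.
\end{lemma}

\begin{proof}
\noindent\textbf{Choice of a prime.}
Let finitely many non-zero classes $x$ be given, with values in the spaces $V$ or their Cartier duals. Assume that there are at most two if $\kappa=\F_p$. We claim that there is a prime $q$ as in the statement at which they are all locally non-zero.

View $x$ as a cocycle on $\mathbf G$, and put $\mathbf N=\prod_mG_{M_m}$. Since $\SL_2(\Z_p)$ is perfect, $\mathbf G/\mathbf N$ has a central element acting on $V$ by $-1$. So $x|_{\mathbf N}\neq0$, and its image spans $V$ by irreducibility. Hence
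\[ \tau\mapsto x(\tau\sigma)=x(\tau)+x(\sigma)\in V/(\sigma-1)V \]
is a non-constant affine function on $\mathbf N$. Its zero set is empty or is a coset of a subgroup, which has infinite index in characteristic $0$ and index $p$ otherwise. Choose $\tau$ outside all these cosets. By Chebotarev's theorem, choose degree one primes $q_m$ whose Frobenius elements approximate $\tau_m\sigma_m$ with increasing precision. They are allowed by (ii). This proves the claim.

\smallskip\noindent\textbf{Changing the local condition.}
By (ii), $H^1(k'_q,V)$ is a plane which contains the unramified line. When $k'=K$, the conjugate prime has no cohomology, by (iv). The primes previously adjoined have no cohomology, by (i). So the Selmer group of $V$ and its dual have the same dimension. This remains true whenever the local condition at $q$ is a line.

By duality, the images at $q$ of the two Selmer groups relaxed at $q$ are exact annihilators. There are two cases.
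\begin{itemize}
\item Suppose that both Selmer groups have non-zero localization at $q$. Then both images are the unramified lines. Replacing the unramified line by any other line replaces each Selmer group by the kernel of localization. The dimension drops by one.
\item Suppose that both Selmer groups vanish. Then both images are lines. The Selmer groups remain zero for all but one choice of line at $q$.
\end{itemize}
We repeat this step, each time using the claim for all $V$ whose Selmer group is non-zero. We obtain primes $q_1,\dots,q_r$ and lines $\Lambda_i$ for which all the Selmer groups vanish.

In characteristic $0$, (iii) identifies $H^1(k'_{q_i},V)$ with the space of $\kappa$-valued characters of the decomposition group, and we take the same $\Lambda_i$ for all $V$. If $|\cV|=1$, only the first case occurs, so any ramified lines $\Lambda_i$ will do.

\smallskip\noindent\textbf{The order of vanishing.}
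Let $C$ be the Selmer complex of the new family, and put $W=H^1(C\otimes_{z'}\kappa)$. Then $W$ injects into $\bigoplus_iH^1(k'_{q_i},V)/\Lambda_i$, so $\dim W\leq r$.

A tangent vector at $z'$ is an additive character $\rho$ of $\mathbf G$. Its Bockstein map $W\to H^2(C\otimes_{z'}\kappa)$ is $x\mapsto x\cup\rho$. A class in the kernel satisfies $x\cup\rho=0$ locally at each $q_i$. If $\rho$ is ramified at $q_i$, this condition defines a ramified line. In characteristic $0$ that line is spanned by $\rho$ itself, so the variables $X_i,Y_i$ let us make it equal to $\Lambda_i$. For such $\rho$ the Bockstein map is injective. The determinant then vanishes to order $\dim W\leq r$ in the direction $\rho$.
\end{proof}

Suppose that $\kappa$ has characteristic $0$. Let $u_i$ be the linear factor of the Euler factor at $q_i$ which vanishes at $z'$, and put $I_i=(X_i,u_i)$. In our applications $u_i$ is the same for all of $\cV$. The $X_i$ and $u_i$ form part of a regular system of parameters at $z'$, so elements of $\bigcap_iI_i$ vanish to order at least $r$. By $(*)$, each determinant lies in $\bigcap_iI_i$.

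\begin{corollary}\label{c:branch}
In the local ring at $z'$, each irreducible factor of each determinant lies in some $I_i$. If $|\cV|=1$, the leading form of the determinant is a non-zero multiple of $X_1\cdots X_r$.
\end{corollary}
\begin{proof}
If a factor lies in no $I_i$, then its cofactor lies in all of them. The cofactor has order at least $r$, so the factor is a unit. If $|\cV|=1$, the leading form is multilinear in the pairs $(X_i,u_i)$, and it has no zero with $X_1\cdots X_r\neq0$.
\end{proof}

\section{Main results}

\subsection{Separating characters of $p$-power order}

\begin{theorem}\label{t:overK}
For every $\varphi$ as in Corollary \ref{c:norm}, $\bL(\varphi)\sim\ba(\varphi)$ in $\cO[[\Gamma]]$. Consequently $\bL^Q\sim\ba^Q$ in $\Z_p[[\Gamma]][G']$ whenever $Q$ consists of allowed primes.
\end{theorem}

\begin{proof}
The second statement follows from the first by Lemma \ref{l:divide}. For the first, take a family over $L$ with one variable, and let $t\in R$ be the group element which generates the factor $\Z_p$. By Corollary \ref{c:norm}(1), it suffices to show that $\ba_\varphi$ divides $\bL_\varphi$ in $R[1/p]$. Suppose not, and let $\pi_0\mid\ba_\varphi$ be an irreducible element along which $\bL_\varphi/\ba_\varphi$ has a pole.

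\smallskip\noindent\textbf{Choice of a point.}
Since $d\geq2$, there is a primitive $\gamma\in\Gamma$ such that $\gamma-1$ does not divide the reduction of $\bL(\varphi)$ modulo $\varpi$. Put $\lambda=1+p$ and $u=1-\lambda\gamma t$.

The image of $\pi_0$ in $R/(u)=\cO[[\Gamma]]$ is a non-unit which is non-zero modulo $(\varpi,\gamma-1)$. So there is a point $z$ of characteristic $0$ at which $\pi_0=u=0$ and $\gamma\neq1,\lambda^{-1}$.

Choose $\sigma_m\in G_K$ which acts on $T$ by $\operatorname{diag}(\lambda,\lambda^{-1})$, lies in $\ker\varphi$, and maps to $\gamma t$. Then (i)--(iv) hold for $\cV=\{\varphi\}$. Adjoin primes by Lemma \ref{l:minimal}, and mark the elements of the new family with a dash. Here $u_i=1-\lambda\gamma t(1+Y_i)$.

\smallskip\noindent\textbf{Claim.}
\emph{Every irreducible factor $\pi$ of $\ba'_\varphi$ which lies in some $I_i$ divides $\bL'_\varphi$.}

\smallskip
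Enlarge $\cO$ so that the factors of $\ba'_\varphi$ remain irreducible over all finite extensions. Let $\bT$ be the formal torus of characters of the group $\Z_p^s$ of the new family. The elements $\ba'_\varphi$ and $\bL'_{\varphi^j}$ are non-zero modulo $\varpi$ at the identity of $\bT$. So, after a change of variables in $\cO[[\Gamma]]$, we may regard them as distinguished polynomials in one variable.

Let $x\in\bT$ be a torsion point. The limit of Corollary \ref{c:norm}(2) shows that $\pi(x)$ has a factor in common with $\bL'_{\varphi^j}(x^j)$ for some $j\in\Z_p^*$.

Suppose that a subtorus of $\bT$ preserves the hypersurface $\pi=0$. By Corollary \ref{c:branch}, the leading form of $\pi$ at $z'$ is a product of distinct variables which includes $X_i$. So the character $1+X_i$ is trivial on the subtorus. The subtorus then preserves the component $X_i=u_i=0$ of the locus $\pi=X_i=0$. So the character $b=t(1+Y_i)$ is also trivial on it.

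We may therefore apply Lemma \ref{l:rigid}, with $\nu_0$ the cocharacter which moves only $t$. We find $j\in\Z_p^*$ and $\zeta\in\mu_{p^\infty}$ such that
\[ \pi(x)\ \text{ divides }\ \bL'_{\varphi^j}(\nu_0(\zeta)x^j). \]
Set all $X_k$ and $Y_k$ to $0$. Since $\pi\in I_i$, property $(*)$ shows that $u$ divides
\[ \bL_{\varphi^j}(\zeta t^j)\cdot\prod_{\pm,\pm}\big(1-\lambda^{\pm1}\gamma^{\pm1}\zeta t^j\big)^r. \]
By the choice of $\gamma$, the first factor is non-zero modulo $(u,\varpi,\gamma-1)$. So one of the other factors vanishes when $t=(\lambda\gamma)^{-1}$. This forces $j=\pm1$. Since $\lambda$ is not a root of unity, it also forces $\zeta=1$.

If $j=1$ the claim follows. If $j=-1$, we use $\bL'_{\varphi^{-1}}(x^{-1})\sim\bL'_\varphi(x)$. This may be checked at torsion points, as both sides are distinguished polynomials up to units. There it follows from Corollary \ref{c:norm}(3) and the symmetry of the Euler factors displayed above. This proves the claim.

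\smallskip
By Corollary \ref{c:branch}, $\ba'_\varphi$ is square-free in the local ring at $z'$, and each of its local factors lies in some $I_i$. By the claim, $\ba'_\varphi$ divides $\bL'_\varphi$ in that ring. Set the new variables to $0$ and cancel the Euler factors. We find that $\bL_\varphi/\ba_\varphi$ is regular at $z$, a contradiction.
\end{proof}

\subsection{Separating characters of order prime to $p$}
Consider a family over $F$, and a character $\psi$ of $P$. At each level $m$, restrict the characters to $L$ and evaluate Theorem \ref{t:overK} at the trivial character of $\Gamma$. The factors $e_p$ are units by (A2). In the limit we obtain
\begin{equation}\label{e:product}
\prod_{\eta\in\Xi}\theta_{\eta\psi}\sim c\prod_{\eta\in\Xi}a_{\eta\psi},\qquad c=\Omega_K\Big/\prod_{\eta\in\Xi}\Omega^{\sgn(\eta)}.
\end{equation}
We will use families in which all $a_{\eta\psi}\neq0$. At some finite level, the same non-zero $L$-value is then algebraic in both normalizations, so $c\in\overline\Q^{\,*}$.

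\begin{theorem}\label{t:separate}
In any family over $F$ with $a_{\eta\psi}\neq0$ for all $\eta\in\Xi$, each $\theta_{\eta\psi}/a_{\eta\psi}$ is a unit of $R[1/p]$.
\end{theorem}

\begin{proof}
For $A\subset\Xi$ put $\theta_A=\prod_{\eta\in A}\theta_{\eta\psi}$ and $a_A=\prod_{\eta\in A}a_{\eta\psi}$. Call $A$ \emph{balanced} if $\theta_A/a_A$ is a unit after inverting $p$, in the given family and in all its extensions. By \eqref{e:product}, $\Xi$ is balanced and every $\theta_A$ is non-zero.

Let $\delta\in\Gal(K/F)$ fix $\sqrt{-\ell_0}$ or $\sqrt{-\ell_0\ell_1}$. Such elements generate $\Gal(K/F)$. It therefore suffices to show that if $A$ is balanced, then so is each set
\[ A'=\{\eta\in A:\eta(\delta)=\zeta\},\qquad \zeta\in\mu_{p-1}. \]
These sets partition $A$, so it is enough to show that $a_{A'}$ divides $\theta_{A'}$ in $R[1/p]$. Put $A''=A\smallsetminus A'$.

Suppose that, in some family, $\theta_{A'}/a_{A'}$ has a pole along an irreducible element $\pi_0$ prime to $\varpi$. After adjoining variables we may assume $s\geq2$. Choose a primitive $\gamma\in\Z_p^s$ such that $\gamma-1$ does not divide $\pi_0$ modulo $\varpi$. For $\lambda\in\zeta^{-1}(1+p\Z_p)$, put $u=1-\lambda\zeta\gamma$. The locus $\pi_0=u=0$ in $\operatorname{Spec}R[1/p]$ is non-empty, of pure codimension $2$.

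Condition (i) fails only on a closed set of codimension $2$, and the hypersurfaces $u=0$ are pairwise disjoint as $\lambda$ varies. So we can choose $\lambda$, not a root of unity, with two properties: $u$ does not divide $\theta_{A''}$, and (i) holds at some point $z$ where $\pi_0=u=0$.

Choose $\sigma_m\in G_F$ which acts by $\delta$ on $K$ and by $\operatorname{diag}(\lambda,\lambda^{-1})$ on $T$, lies in $\ker\psi$, and maps to $\gamma$. Apply Lemma \ref{l:minimal} to $\cV=\{\eta\psi:\eta\in A'\}$, and mark the new elements with a dash.

For $\eta\in A''$, the Euler factor at $q_i$ restricts on the old variables to
\[ (1-\lambda\eta(\delta)\gamma)(1-\lambda^{-1}\eta(\delta)\gamma). \]
This is prime to $u$. By $(*)$, the element $\theta'_{A''}$ lies in no $I_i$. By Corollary \ref{c:branch}, it is prime to $a'_{A'}$ in the local ring at $z'$. Since $A$ is balanced, $a'_{A'}$ divides $\theta'_{A'}$ in that ring. Set the new variables to $0$ and cancel the Euler factors. We find that $\theta_{A'}/a_{A'}$ is regular at $z$, a contradiction.
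\end{proof}

\subsection{Application to Fitting ideals}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\chi$, and make the choices of \S\ref{ss:fields}. For each $\eta\in\Xi$, apply Lemma \ref{l:minimal} to the trivial family with $\kappa=\F_p$ and $\cV=\{\eta\}$. We take $\sigma$ to be trivial on $K$ and to act on $T$ by $n(1)$. This gives a family in which $a_\eta\not\equiv0\pmod p$.

Choose these families with disjoint sets of primes, and take their product, which is an extension of each. Then adjoin a variable in which every $v\in\Sigma$ has non-trivial Frobenius. In the resulting family, all $a_\eta$ and all Euler factors at $\Sigma$ are non-zero modulo $p$. With the Euler factors at $\Sigma$ removed, $a_{\eta\psi}$ is congruent to $a_\eta$. So all $a_{\eta\psi}$ are non-zero, and Theorem \ref{t:separate} applies.

We now return to the original pair $(E,\chi)$. The twist by $\varepsilon$ does not change $a_{\chi\psi}$, and it changes $\theta_{\chi\psi}$ by a unit and a non-zero constant. Take $\cO=\Z_p$. Let $\Theta,\mathcal A\in R[P]$ be the limits of the $\chi$-components of the Mazur--Tate elements and of the determinants, for the compositum of $H$ with the field of $\Psi_m$. Here the Euler factors are removed at $S$ and at the primes of the family.

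By Theorem \ref{t:separate}, $\psi(\Theta)/\psi(\mathcal A)$ is a unit after inverting $p$, for every character $\psi$ of $P$. The augmentation of $\mathcal A$ is non-zero modulo $p$. By Lemma \ref{l:divide},
\begin{equation}\label{e:U}
\Theta=\mathcal U\mathcal A,\qquad \mathcal U\in R[P]\cap R[P][1/p]^*.
\end{equation}
Set all $X_i$ to $0$, and cancel the Euler factors at the $q_i$, which are non-zero-divisors. Then set the remaining variables to $0$. This gives the $\chi$-component of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
The ring $R[P]$ is local, so the element $\mathcal U$ of \eqref{e:U} is a unit if and only if $\theta_\chi/a_\chi\in R^*$.

Let $S_0$ be the smallest choice of $S$ for $H_0$. Fix a triple $(\varepsilon,\ell_0,\ell_1)$ satisfying those conditions of \S\ref{ss:fields}, for $S_0$, which do not involve $p$. This triple can be used for every admissible $p$ which splits completely in $F(\varepsilon,\sqrt{-\ell_0},\sqrt{\ell_1})$. Its constant $c$ in \eqref{e:product} is a non-zero algebraic number independent of $p$. The same is true of the constant introduced by the twist. We discard the finitely many $p$ at which either constant is not a unit.

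Given $H_1$ and $S$, choose the family in the previous proof so that it serves for this fixed triple as well. To do this, take all its primes to be completely split in the fields attached to both triples, and include the families for both sets $\Xi$.

For the fixed triple, each $\theta_\eta$ lies in $R$ by Lemma \ref{l:divide}. Hence each $\theta_\eta/a_\eta$ lies in $R$, by Theorem \ref{t:separate} and the same lemma. By \eqref{e:product} their product is a unit. So $\theta_\chi/a_\chi\in R^*$.

It remains to vary the triple. We may take $\varepsilon$ to be ramified at exactly one prime above a new completely split rational prime, and $\ell_0,\ell_1$ to be new primes. The splitting conditions for $N$ successive triples are then independent. The admissible primes for which none of them can be used have relative density at most $(1-2^{-[F:\Q]-2})^N$. This tends to $0$, and there are finitely many $\chi$.
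\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mt}]
The module $\Sel^S(E/H)^\vee$ surjects onto $\Sel_{p^\infty}(E/H)^\vee$, with finite kernel. The latter has a quotient $\Z_p^r$ with trivial action. Fitting ideals grow under surjections, which gives the first two assertions. Finally, Theorem \ref{t:main} shows that $\xi(a^S_H)\neq0$ if and only if $L(E,\xi,1)\neq0$, and this condition is the same for $\xi$ and $\xi^{-1}$.
\end{proof}

\appendix
\section{Torsion points on formal tori}

Let $\bT$ be a formal torus over $\cO$, with cocharacter lattice $\Z_p^s$. We use the following theorem of Monsky \cite{Mo} and Serban \cite{Sb}: \emph{the torsion points at which an ideal of $\cO(\bT)$ vanishes are the torsion points of a finite union of torsion translates of subtori.}

Let $\mathcal B$ be a power series ring over $\cO$. Let $\pi$ and $f_j$, for $j\in\Z_p^*$, be distinguished polynomials over $\mathcal B\,\widehat\otimes\,\cO(\bT)$. Suppose that $f_j$ depends only on $j$ modulo a fixed power $p^k$, and that $\pi$ is irreducible over every finite extension of $\cO$.

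\begin{lemma}\label{l:rigid}
Let $b,b'$ be independent characters of $\bT$, and let $\nu_0$ be a cocharacter with $\langle b,\nu_0\rangle=1$. Suppose that:
\begin{enumerate}
\item for each torsion point $x$, there is a $j$ such that $\pi(x)$ and $f_j(x^j)$ have a common factor;
\item $b$ and $b'$ are trivial on every subtorus which preserves the hypersurface $\pi=0$.
\end{enumerate}
Then $\pi(x)$ divides $f_j(\nu_0(\zeta)x^j)$ for some $j\in\Z_p^*$ and $\zeta\in\mu_{p^\infty}$.
\end{lemma}

\begin{proof}
For each class $i$ modulo $p^k$, apply the theorem to the coefficients of the resultant of $\pi(x)$ and $f_i(x')$. We obtain finitely many pairs $(i,Z)$, where $Z\subset\bT\times\bT$ is a translate of a subtorus on which this resultant vanishes. They account for all the points $(x,x^j)$ in (1).

Say that a cocharacter $\nu$ \emph{belongs} to $(i,Z)$ if, for infinitely many $\epsilon\in\mu_{p^\infty}$, we have $(\nu(\epsilon),\nu(\epsilon)^{j_\epsilon})\in Z$ for some $j_\epsilon\equiv i$. Every $\nu$ belongs to some pair. So there is one pair such that the $\nu$ belonging to it in any neighbourhood of $\nu_0$ are Zariski dense in $\Q_p^s$. Let $W\subset\Q_p^s\times\Q_p^s$ be the tangent space of this $Z$. For each such $\nu$, a limit point $j(\nu)$ of the $j_\epsilon$ satisfies $(\nu,j(\nu)\nu)\in W$.

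Thus $W$ surjects onto both factors, so it is the graph of an isomorphism $\Q_p^s/W_1\to\Q_p^s/W_2$. Over $Z$, the polynomials $\pi(x)$ and $f_i(x')$ have a common irreducible factor. The subtorus with tangent space $W_1$ acts on the first coordinate of $Z$ and fixes $f_i(x')$. Being connected, it fixes this factor. The zero locus of the factor dominates $\pi=0$, so the subtorus preserves $\pi=0$. By (2), $W_1$ has codimension at least $2$, and $b$ vanishes on it.

The linear map $\Q_p^s\to\Q_p^s/W_2$ defined by $W$ is proportional to the projection at a Zariski dense set of points. The projection has rank at least $2$, so the constant of proportionality $j$ is independent of the point. Hence $W_1=W_2$, and $j=j(\nu)\equiv i$ for our $\nu$ near $\nu_0$. Writing $\bT_1$ for the subtorus, we have
\[ Z=\{(x,x'):x'x^{-j}\in\tau\bT_1\} \]
for some torsion point $\tau$.

For $\nu$ and $\epsilon$ as above, put $\zeta=\epsilon^{j_\epsilon-j}$, so that $\nu(\zeta)\in\tau\bT_1$. If $\nu$ is near $\nu_0$, then $\langle b,\nu\rangle$ is a unit. Applying $b$ shows that the order of $\zeta$ is at most the order of $\tau$. So $\nu(\zeta)=\nu_0(\zeta)$ once $\nu$ is near enough to $\nu_0$. Then $Z$ contains $(x,\nu_0(\zeta)x^j)$ for all $x$. The resultant of $\pi(x)$ and $f_j(\nu_0(\zeta)x^j)$ is therefore zero, and the lemma follows because $\pi$ is irreducible.
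\end{proof}

\end{document}
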